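\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfD}{{\sf D}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\lip}{{\rm lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\BB}{{\bf B}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The Poincar\'e exponent of deformed Heisenberg groups]{The sharp Poincar\'e exponent for metric doubling deformations of Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
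\keywords{Poincar\'e inequality, Heisenberg group, metric doubling measure, strong $A_\infty$ weight, quasisymmetric map, relaxation}
\subjclass[2020]{30L10, 30L15, 53C17, 49J45}

\begin{document}

\begin{abstract}
We determine the exponents $p$ for which the $p$-Poincar\'e inequality holds in every metric doubling deformation of the Heisenberg group $\HH^n$, or equivalently in every Ahlfors $(2n+2)$-regular space quasisymmetric to $\HH^n$. They are exactly the exponents $p\ge 2+2/n$. This settles, for all exponents and in all dimensions, a problem raised for $p=1$ by Heinonen and Semmes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

David and Semmes \cite{DS90} discovered that the basic inequalities of first order calculus on $\R^n$ survive very rough conformal changes of the metric. If a doubling measure $\mu$ is such that $\mu(B_{|x-y|}(x))^{1/n}$ is comparable to a distance, then $\R^n$ with this distance and with the measure $\mu$ satisfies the $1$-Poincar\'e inequality. The reason is topological, as explained by Semmes \cite{Sem96}: a hypersurface separating two points cannot be small in dimension $n-1$, and $n$ is also the Hausdorff dimension of the deformed space.

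The Heisenberg group $\HH^n$, with its Carnot--Carath\'eodory distance $\sfd$, satisfies the $1$-Poincar\'e inequality too \cite{Jer86}. However, its Hausdorff dimension $Q:=2n+2$ exceeds its topological dimension. It can be deformed in the same way as $\R^n$.

\begin{definition}\label{def:deformation}
A \emph{metric doubling deformation} of $\HH^n$ is a triple $(\HH^n,\sfD,\mu)$, where $\mu$ is a doubling measure on $(\HH^n,\sfd)$ and $\sfD$ is a distance such that, for some $C\ge1$,
\begin{equation}\label{eq:deformation}
C^{-1}\sfD(x,y)\le \mu\big(B_{\sfd(x,y)}(x)\big)^{1/Q}\le C\,\sfD(x,y)\qquad\text{for all }x\ne y.
\end{equation}
Its \emph{data} are $n$, $C$ and the doubling constant of $\mu$.
\end{definition}

Heinonen and Semmes asked whether the $1$-Poincar\'e inequality is preserved by such deformations of the Heisenberg group \cite[Question 21]{HS97}. The theory of quasisymmetric maps gives a much weaker conclusion. Every deformation satisfies the $Q$-Poincar\'e inequality \cite{HK98,Tys98}, and also a $p$-Poincar\'e inequality for some $p<Q$ depending on the deformation \cite{KM98}. In the other direction, Huang and Bian \cite{HB26} recently answered the question negatively. Using a power of the distance from the vertical cylinder over the Koch curve, they built a deformation of $\HH^1$ that satisfies the $p$-Poincar\'e inequality if and only if $p>3-\log 3/\log 2\approx1.415$. This leaves undecided the exponents between that number and $4$. For $n\ge 2$, as far as we know, no exponent below $Q$ was known to work for all deformations.

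The goal of this paper is to find the exact threshold.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $1\le p<\infty$. The following are equivalent:
\begin{itemize}
\item[(i)] every metric doubling deformation of $\HH^n$ satisfies the $p$-Poincar\'e inequality;
\item[(ii)] every Ahlfors $Q$-regular metric measure space quasisymmetric to $\HH^n$ satisfies the $p$-Poincar\'e inequality;
\item[(iii)] $p\ge Q/n=2+2/n$.
\end{itemize}
\end{theorem}

So in $\HH^1$ no exponent below $4$ is preserved, while for $n\ge2$ the exponent $2n+2$ improves to one that is at most $3$. The exponent $p=2$ is never preserved.

Let us explain where $Q/n$ comes from. Write $\d\mu=\omega^Q\,\d x$. The $p$-energy of a function $u$ in the deformed space corresponds to
\begin{equation}\label{eq:energy}
\int |\nabla u|^p\,\omega^{Q-p}\,\d x,
\end{equation}
where $\nabla$ is the horizontal gradient. The group $\HH^n$ contains many isometric copies of $\R^n$. On each of them the Euclidean topological argument bounds the oscillation of $u$ by an integral of $|\nabla u|\,\omega^{n-1}$. The integrand in \eqref{eq:energy} is the $p$-th power of this quantity exactly when $p=Q/n$.

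To prove sharpness we show that there is no similar estimate in dimension $n+1$ or higher. The Euclidean argument rests on the fact that the integral of a Jacobian determinant depends only on boundary values. This fails in a strong way for large minors of the horizontal differential.

\begin{theorem}\label{thm:minors}
Let $n+1\le m\le 2n$. For every $A\in\R^{m\times 2n}$ and $\eps>0$ there exists $\varphi\in C_c^\infty(B_1(0);\R^m)$ such that all $m\times m$ minors of $A+\nabla\varphi$ have norm less than $\eps$ in $L^2(B_1(0))$.
\end{theorem}

A change of behavior at degree $n+1$ is familiar from Rumin's complex \cite{Rum94}. Our proof of Theorem \ref{thm:minors} is direct: we find a determinant that dominates the squared minors and has negative second variation in the direction of a conjugate CR function. Together with laminations, this gives a function $u$ and a weight that is very small where $u$ varies but creates no shortcuts at larger scales. We then repeat this pattern at infinitely many scales. The relaxation arguments are modeled on those of the vectorial calculus of variations \cite{Dac08}. The construction of a metric by multiplying weights over scales follows the general scheme of Keith--Laakso \cite{KL04} and Carrasco Piaggio \cite{CP13}.

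It would be interesting to compute the analogous threshold for other Carnot groups. We do not know whether it is always the quotient of the Hausdorff dimension by an integer.

\subsection{Structure of the paper}
Section \ref{sec:prelim} fixes the notation and collects the known results that we use. Section \ref{sec:planes} contains the estimates behind the inequality for $p=Q/n$. In Section \ref{sec:relax} we prove Theorem \ref{thm:minors} and show that an energy related to \eqref{eq:energy} relaxes to zero when $p<Q/n$. Section \ref{sec:onescale} turns this into one step of the construction of a weight. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Sections \ref{sec:relax} and \ref{sec:onescale} do not depend on Section \ref{sec:planes}.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\approx b$ if $a\lesssim b\lesssim a$. The parameters on which constants may depend are specified along the way. For a matrix $A$, $|A|$ is the operator norm and $\|A\|$ is the Hilbert--Schmidt norm.

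\subsection{The Heisenberg group}
Let ${\sf j}:=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, let $J:={\sf j}\oplus\dots\oplus{\sf j}\in\R^{2n\times2n}$ and let $\sigma(z,z'):=z^TJz'$ be the symplectic form. The group $\HH^n$ is $\R^{2n}\times\R$ with the product
\[
(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\sigma(z,z')\big).
\]
We set $\pi(z,t):=z$ and $\delta_r(z,t):=(rz,r^2t)$. The horizontal left-invariant vector fields are
\[
X_i=\partial_{z_{2i-1}}-\tfrac12 z_{2i}\,\partial_t,\qquad Y_i=\partial_{z_{2i}}+\tfrac12z_{2i-1}\,\partial_t,\qquad i=1,\dots,n.
\]
For $\varphi\colon\HH^n\to\R^N$ we denote by $\nabla\varphi$ the $N\times 2n$ matrix with columns $X_1\varphi,Y_1\varphi,\dots,X_n\varphi,Y_n\varphi$. Thus $\nabla\pi=I$. Sobolev spaces on $\HH^n$ are defined by means of $\nabla$.

The Carnot--Carath\'eodory distance $\sfd$ is geodesic and left-invariant, and $\sfd(0,(z,t))\approx|z|+|t|^{1/2}$. Unless otherwise stated, metric notions refer to $\sfd$. We write $B_r(x)$ for the open ball, $\BB:=B_1(0)$, and $N_r(S)$ for the closed $r$-neighborhood of a set $S$. The Lebesgue measure $|\cdot|$ is left and right invariant, and $|B_r(x)|=r^Q|\BB|$. If $\gamma\colon[0,1]\to\HH^n$ is Lipschitz and $\alpha:=\pi\circ\gamma$, then $\alpha$ and $\gamma$ have the same length and
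\begin{equation}\label{eq:area}
\gamma_0^{-1}\gamma_1=\Big(\alpha_1-\alpha_0,\ \frac12\int_0^1\sigma(\alpha-\alpha_0,\dot\alpha)\Big).
\end{equation}

A symplectic matrix $S$ acts on $\HH^n$ by the measure preserving automorphism $(z,t)\mapsto(Sz,t)$, and $\nabla(\varphi\circ S)=((\nabla\varphi)\circ S)S$. The group ${\rm U}(n)$ of orthogonal symplectic matrices acts by isometries. It commutes with $J$ and is transitive on the unit sphere of $\R^{2n}$.

By \cite{Jer86}, for every ball $B$ of radius $r$ and every Lipschitz function $u$ we have
\begin{equation}\label{eq:jerison}
\fint_B|u-u_B|\,\d x\le C(n)\,r\fint_B|\nabla u|\,\d x,\qquad u_B:=\fint_B u\,\d x.
\end{equation}
A \emph{partition of unity at scale $r$} consists of a maximal $r$-separated set $\{x_i\}$ and of smooth functions $\psi_i\ge0$, supported in $B_{2r}(x_i)$, with $\sum_i\psi_i=1$ and $r|\nabla\psi_i|+r^2|\nabla\nabla\psi_i|\le C(n)$.

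\subsection{Deformations and the Poincar\'e inequality}
Let $(\HH^n,\sfD,\mu)$ be a metric doubling deformation. Since $\mu$ is doubling and $\sfd$ is geodesic and unbounded, there is $\theta_0<1$ with
\begin{equation}\label{eq:reverse}
\mu(B_r(x))\le\theta_0\,\mu(B_{2r}(x))\qquad\text{for all }x,r.
\end{equation}
It follows from \eqref{eq:deformation} that the identity $(\HH^n,\sfd)\to(\HH^n,\sfD)$ is quasisymmetric, and that a ball $B=B_r(x)$ lies between two $\sfD$-balls centered at $x$ with radii comparable to $\mu(B)^{1/Q}$. Moreover $(\HH^n,\sfD,\mu)$ is Ahlfors $Q$-regular.

Conversely, suppose that $(\HH^n,\sfD,\mu)$ is Ahlfors $Q$-regular and that the identity is quasisymmetric. Then $B_{\sfd(x,y)}(x)$ and $B_{2\sfd(x,y)}(x)$ lie between $\sfD$-balls with radii comparable to $\sfD(x,y)$. So $\mu$ is doubling for $\sfd$ and \eqref{eq:deformation} holds. This is the equivalence of (i) and (ii) in Theorem \ref{thm:main}.

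Set $\lip_\sfD u(x):=\limsup_{y\to x}|u(y)-u(x)|/\sfD(x,y)$. The deformation satisfies the (weak) \emph{$p$-Poincar\'e inequality} if there are $C,\lambda\ge1$ such that
\[
\fint_{B}\Big|u-\fint_Bu\,\d\mu\Big|\,\d\mu\le Cr\Big(\fint_{\lambda B}(\lip_\sfD u)^p\,\d\mu\Big)^{1/p}
\]
for every $\sfD$-ball $B$ of radius $r$ and every $\sfD$-Lipschitz function $u$. By \cite{Kei03} this is equivalent to the formulation with upper gradients. We need two known results.

\begin{proposition}[\cite{HK98}, \cite{KK11}]\label{prop:Ainfty}
We have $\d\mu=\omega^Q\,\d x$ for an $A_\infty$ weight $\omega^Q$. In particular, for every $\eps>0$ there is $\eps'>0$, depending only on $\eps$ and the data, such that $|E|\le\eps|B|$ whenever $E$ is a Borel subset of a ball $B$ with $\mu(E)\le\eps'\mu(B)$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 3.3]{HK00}}]\label{prop:pointwise}
Let $p>1$, and let $M_R$ be the centered maximal operator of $(\HH^n,\sfD,\mu)$ restricted to radii at most $R$. Suppose there is $C$ such that every $\sfD$-Lipschitz function $u$, with $g:=\lip_\sfD u$, satisfies
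\[
|u(x)-u(y)|\le C\,\sfD(x,y)\big(M_{C\sfD(x,y)}g^p(x)+M_{C\sfD(x,y)}g^p(y)\big)^{1/p}
\]
for all $x\neq y$. Then the $p$-Poincar\'e inequality holds, quantitatively.
\end{proposition}

\section{Estimates along horizontal planes}\label{sec:planes}

In this section $(\HH^n,\sfD,\mu)$ is a metric doubling deformation, $\d\mu=\omega^Q\,\d x$, and constants depend only on the data. We begin with a standard fact.

\begin{lemma}\label{lem:sobolev}
If $u$ is $\sfD$-Lipschitz, then $u\in W^{1,Q}_{\rm loc}(\HH^n)$ and $|\nabla u|\lesssim\omega\,\lip_\sfD u$ almost everywhere.
\end{lemma}

\begin{proof}
Take a partition of unity at scale $r$ and set $u_r:=\sum_iu(x_i)\psi_i$. Then $u_r\to u$ locally uniformly as $r\to0$, and by \eqref{eq:deformation}
\[
|\nabla u_r(x)|\lesssim\frac1r\sup_{B_{2r}(x)}|u-u(x)|\lesssim\Big(\fint_{B_{2r}(x)}\omega^Q\Big)^{1/Q}\sup_{0<\sfd(x,y)<2r}\frac{|u(y)-u(x)|}{\sfD(x,y)}.
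\]
The first factor on the right converges to $\omega$ in $L^Q_{\rm loc}$. The second is bounded and converges pointwise to $\lip_\sfD u$. The claim follows by passing to a weak limit of $\nabla u_r$.
\end{proof}

The next lemma is a version of the degree argument of \cite{DS90,Sem96}. For $u$ close to a characteristic function, it says that a hypersurface separating two points has a definite weighted area.

\begin{lemma}\label{lem:degree}
Let $U:=\{z\in\R^n:|z|<6\}$ and let $a,b\in\R^n$ with $|a|,|b|\le1$. Let $u\in W^{1,Q}(U)$ and $V\in W^{1,Q}(U;\R^n)$ be continuous, and assume that
\[
|V(z)-z|\le\tfrac12\min\{|z-a|,|z-b|\}\qquad\text{for all }z\in U.
\]
Then
\[
|u(b)-u(a)|\le C(n)\int_U|\d u|\,|\d V|^{n-1}\big(|z-a|^{1-n}+|z-b|^{1-n}\big)\,\d z.
\]
\end{lemma}

\begin{proof}
The case $n=1$ is trivial, so let $n\ge2$. We may assume $u(a)<u(b)$. Truncating $u$ at the levels $u(a)+\eps$ and $u(b)-\eps$, and letting $\eps\to0$ at the end, we may also assume that $u$ is constant near $a$ and near $b$.

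Fix $\chi\in C_c^\infty(\{|z|<2\})$ with integral $1$ and set
\[
F_a(z):=(z-a)\int_1^\infty\chi(a+s(z-a))\,s^{n-1}\,\d s.
\]
This vector field is smooth away from $a$, has compact support in $\{|z|<2\}$ and satisfies $|F_a(z)|\lesssim|z-a|^{1-n}$. Integration along segments from $a$ gives $\int\d\phi(F_a)=\int\chi\phi-\phi(a)$ for smooth $\phi$. Let $\beta$ be the $(n-1)$-form obtained by contracting the volume form with $F_a-F_b$. Then $\int\d\phi\wedge\beta=\phi(b)-\phi(a)$, and $\beta$ is smooth and closed on $\R^n\setminus\{a,b\}$.

For $s\in[0,1]$ the maps $V_s(z):=(1-s)z+sV(z)$ satisfy
\begin{equation}\label{eq:homotopy}
|V_s(z)-a|\ge\tfrac12|z-a|,\qquad|V_s(z)-b|\ge\tfrac12|z-b|,\qquad |V_s(z)|\ge2\ \text{ if }|z|\ge5.
\end{equation}
Let $U'$ be obtained from $U$ by removing two small closed balls centered at $a$ and $b$, near each of which $u$ is constant. If $u$ and $V$ are smooth, the homotopy formula gives $V^*\beta-\beta=\d\gamma$ on $U'$, with $\gamma=0$ for $|z|\ge5$. Since $\d u\wedge\gamma$ has compact support in $U'$, Stokes' theorem yields
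\[
\int_U\d u\wedge V^*\beta=\int_U\d u\wedge\beta=u(b)-u(a).
\]
This identity extends to the general case by mollification. Indeed, mollifications converge locally uniformly and in $W^{1,n}_{\rm loc}$, and a small uniform perturbation of the homotopy still sends $U'$ away from $a,b$ and $\{|z|\ge5\}$ away from the support of $\beta$. Finally, $|V^*\beta|\lesssim|\d V|^{n-1}(|z-a|^{1-n}+|z-b|^{1-n})$ by \eqref{eq:homotopy}.
\end{proof}

The restriction of $\sfD$ to a horizontal $n$-plane need not be Ahlfors $n$-regular, so the theorem of David and Semmes does not apply to it. Instead we use Lemma \ref{lem:degree} only at points where $\mu$ is not too small at any scale.

\begin{proposition}\label{prop:median}
Let $p=Q/n$. There is $R=R(n)\ge1$ such that for every $\theta>0$ there is $C_\theta$ with the following property. If $u$ is $\sfD$-Lipschitz and $B$ is a ball, then for some $c_B\in\R$
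\[
\big|\{y\in B:|u(y)-c_B|>C_\theta\,I(B)\}\big|\le\theta|B|,\qquad I(B):=\mu(B)^{1/Q}\Big(\fint_{RB}(\lip_\sfD u)^p\,\d\mu\Big)^{1/p}.
\]
\end{proposition}

\begin{proof}
{\bf Step 1: normalization.} Let $L_1=L_3$ and $L_2=L_4$ be the subspaces of $\R^{2n}$ spanned by the odd and by the even coordinate vectors, respectively. We identify them with the abelian subgroups $L_i\times\{0\}$. For every $x$ the map $L_i\ni z\mapsto xz$ is an isometric embedding.

Consider the product map $\Psi(a_1,a_2,a_3,a_4):=a_1a_2a_3a_4$, where $a_i\in L_i$ and $|a_i|\le1$. If $e$ is the first coordinate vector, $\Psi$ sends $(e/2,0,-e/2,0)$ to $0$. It is a submersion there, because the image of its differential contains all $X_i$, all $Y_i$, and $Y_1+\frac12\partial_t$. So there is $r_0=r_0(n)\in(0,1]$ such that the image of the Lebesgue measure under $\Psi$ dominates a positive multiple of the Lebesgue measure on $B_{2r_0}(0)$. We take $R:=11/r_0$.

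The statement is invariant under left translations, dilations, and the substitution $(\sfD,\mu)\mapsto(c\,\sfD,c^Q\mu)$. Hence we assume $B=B_{r_0}(0)$ and $\mu(B)=1$. Put $B^*:=RB=B_{11}(0)$ and $h:=\chi_{B^*}\,\omega^n\,\lip_\sfD u$. Since $np=Q$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\int h\,\d x\lesssim I(B).
\end{equation}
If $I(B)=0$ then $u$ is constant on $B$ by Lemma \ref{lem:sobolev}, so we assume $I(B)>0$.

\smallskip
\noindent{\bf Step 2: a good set.} For $M\ge1$ let
\[
G:=\{x\in B^*:\ \mu(B_s(x))\ge(s/M)^Q\ \text{ for all }0<s\le22\}.
\]
The $5r$-covering lemma and the doubling property give $\mu(B^*\setminus G)\lesssim M^{-Q}$. By Proposition \ref{prop:Ainfty}, $|B^*\setminus G|\to0$ as $M\to\infty$, at a rate depending only on the data. In particular we may assume $G\neq\emptyset$.

Let $\eps:=1/(4n)$, let $y,w\in B^*$ and set $s:=\sfd(y,w)$. If $s>\eps\,\sfd(y,G)$, there is $x\in G$ with $B_s(x)\subset B_{(1+1/\eps)s}(y)$. Then $\sfD(y,w)\gtrsim\mu(B_s(x))^{1/Q}\ge s/M$. Therefore, for some $K\approx M$,
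\begin{equation}\label{eq:almostlip}
\sfd(y,w)\le\eps\,\sfd(y,G)+K\,\sfD(y,w)\qquad\text{for all }y,w\in B^*.
\end{equation}
Define $v=(v_1,\dots,v_{2n})$ by $v_j(y):=\inf_{w\in B^*}\big(\pi_j(w)+K\,\sfD(y,w)\big)$. Each $v_j$ is $K$-Lipschitz for $\sfD$. By \eqref{eq:almostlip}, $\pi_j-\eps\,\sfd(\cdot,G)\le v_j\le\pi_j$ on $B^*$. With Lemma \ref{lem:sobolev} we obtain
\begin{equation}\label{eq:v}
|\nabla v|\lesssim M\omega\quad\text{a.e.},\qquad|v-\pi|\le\tfrac12\,\sfd(\cdot,G)\quad\text{on }B^*.
\end{equation}

\smallskip
\noindent{\bf Step 3: one plane.} Let $L$ be one of the $L_i$ and let $P_L$ be the orthogonal projection onto it. By smooth approximation and Fubini's theorem, for almost every $x$ the maps
\[
z\mapsto u(xz),\qquad V(z):=P_L\big(v(xz)-\pi(x)\big)
\]
belong to $W^{1,Q}_{\rm loc}(L)$, with differentials bounded a.e.\ by $|\nabla u|(xz)$ and $|\nabla v|(xz)$. Fix $a\in L$ with $|a|\le1$, and let $G_a:=\{x\in G\cap B_5(0):xa\in G\}$. If $x\in G_a$ and $|z|<6$, then $|V(z)-z|\le\frac12\min\{|z|,|z-a|\}$ by \eqref{eq:v}. So for almost every $x\in G_a$ Lemmas \ref{lem:sobolev} and \ref{lem:degree} give
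\[
|u(xa)-u(x)|\lesssim M^{n-1}\int_{\{z\in L:|z|<6\}}h(xz)\big(|z|^{1-n}+|z-a|^{1-n}\big)\,\d z.
\]
We integrate in $x$. By right invariance and \eqref{eq:holder},
\begin{equation}\label{eq:oneplane}
\int_{G_a}|u(xa)-u(x)|\,\d x\lesssim M^{n-1}I(B).
\end{equation}

\smallskip
\noindent{\bf Step 4: conclusion.} Fix $a_1,\dots,a_4$ and $\tau>0$. For $x\in B$ the five points $x,\ xa_1,\ \dots,\ xa_1a_2a_3a_4$ lie in $B_5(0)$, and each is a measure preserving function of $x$. By \eqref{eq:oneplane} and Chebyshev's inequality,
\[
\big|\{x\in B:|u(xa_1a_2a_3a_4)-u(x)|>\tau\}\big|\lesssim|B^*\setminus G|+M^{n-1}I(B)/\tau.
\]
Integrating in $a_1,\dots,a_4$ and using the choice of $r_0$, we get the same bound for the measure of $\{(x,y)\in B\times B:|u(y)-u(x)|>\tau\}$. We first choose $M$ large and then $\tau=C_\theta I(B)$ with $C_\theta$ large, so that this measure is at most $\theta|B|^2$. By Fubini's theorem, $c_B:=u(x)$ works for some $x\in B$.
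\end{proof}

\section{Relaxed energies on the Heisenberg group}\label{sec:relax}

For a continuous function $f\colon\R^{N\times2n}\to[0,\infty)$ we define
\[
\widehat f(A):=\inf\Big\{\fint_\BB f(A+\nabla\varphi)\,\d x:\ \varphi\in C_c^\infty(\BB;\R^N)\Big\}.
\]
Then $0\le\widehat f\le f$, and $\widehat f$ is upper semicontinuous. The rescaling $\varphi_{x,r}(y):=r\varphi(\delta_{1/r}(x^{-1}y))$ shows that $\BB$ can be replaced by any ball. The following properties are proved as in the Euclidean case \cite{Dac08}.

\begin{lemma}\label{lem:relax}
Let $A\in\R^{N\times 2n}$.
\begin{itemize}
\item[(i)] For every ball $B$ and $\varphi\in C_c^\infty(B;\R^N)$ we have $\widehat f(A)\le\fint_B\widehat f(A+\nabla\varphi)$.
\item[(ii)] If $A=\frac12(A_++A_-)$ and $A_+-A_-$ has rank at most one, then $\widehat f(A)\le\frac12\big(\widehat f(A_+)+\widehat f(A_-)\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
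(i) Fix $\eps>0$. For $x\in B$ choose $\psi\in C_c^\infty(\BB;\R^N)$ that attains $\widehat f(A+\nabla\varphi(x))$ up to $\eps/2$. If $x$ is a Lebesgue point of the bounded Borel function $\widehat f(A+\nabla\varphi)$, then by continuity of $f$ and $\nabla\varphi$
\[
\fint_{B_r(x)}f(A+\nabla\varphi+\nabla\psi_{x,r})\le\fint_{B_r(x)}\widehat f(A+\nabla\varphi)+\eps
\]
for all small $r$. By Vitali's theorem, finitely many disjoint balls of this kind, contained in $B$, cover $B$ up to measure $\eps$. We add the corresponding functions $\psi_{x,r}$ to $\varphi$, use the sum as a competitor for $\widehat f(A)$, and let $\eps\to0$.

(ii) Write $A_\pm=A\pm w\xi^T$ with $\xi\ne0$. Let $h\colon\R\to\R$ be smooth and periodic with $|h'|\le1$, and such that $h'$ takes each of the values $\pm1$ on a proportion $\frac12-\eps$ of the period. Let $\chi\in C_c^\infty(\BB)$ be equal to $1$ on $B_{1-\eps}(0)$. Apply (i) to $\varphi=k^{-1}\chi\,h(k\,\xi\cdot\pi)\,w$. Since $\widehat f$ is locally bounded, the claim follows by letting $k\to\infty$ and then $\eps\to0$.
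\end{proof}

We now turn to the large minors. Fix $n+1\le m\le2n$, put $a:=n$ and define
\[
\Phi(A):=\det\big(A(I+aJ)A^T\big),\qquad A\in\R^{m\times2n}.
\]
Every $A$ can be written as $LA_0$, with $L\in\R^{m\times m}$ and $A_0A_0^T=I$. Then $\Phi(A)=(\det L)^2\det(I+aA_0JA_0^T)$. The matrix $A_0JA_0^T$ is skew-symmetric, so the last determinant is at least $1$. Hence
\begin{equation}\label{eq:Phi}
\Phi(A)\ge\det(AA^T).
\end{equation}

\begin{lemma}\label{lem:second}
If $AA^T=I$, then $\widehat\Phi(A)<\Phi(A)$.
\end{lemma}

\begin{proof}
{\bf Step 1: normal form.} Both $\Phi$ and $\widehat\Phi$ are unchanged when $A$ is multiplied by an orthogonal matrix on the left or by an element of ${\rm U}(n)$ on the right. The row space $W$ of $A$ has dimension larger than $n$. So $W\cap JW\ne0$, and $W$ contains a $J$-invariant plane. We may therefore assume that
\[
A=I_2\oplus A',\qquad J={\sf j}\oplus J'
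\]
with respect to the splitting $\R^{2n}=\R^2\oplus\R^{2n-2}$. By the normal form of skew-symmetric matrices, $\ker A'$ has an orthonormal basis $e_1,f_1,\dots,e_k,f_k,g_1,\dots,g_l$ such that $\sigma(e_i,f_i)=\kappa_i>0$ and all other pairs are $\sigma$-orthogonal. If $E$ is the matrix with these columns, then
\[
E^TJ'E=\kappa_1{\sf j}\oplus\dots\oplus\kappa_k{\sf j}\oplus0,\qquad 2k+l=2n-m<n.
\]
Some of these blocks may be empty.

\smallskip
\noindent{\bf Step 2: second variation.} Let $P=(P_0\ \ P')\in\R^{2\times2n}$, with $P_0\in\R^{2\times2}$, and let $A_s$ be obtained by adding $sP$ to the first two rows of $A$. Put $G_0:=I+a{\sf j}$ and $G:=I+aJ'$. Taking the Schur complement of the invertible block $A'GA'^T$, we find
\[
\frac{\Phi(A_s)}{\Phi(A)}=\frac{\det\big((I+sP_0)G_0(I+sP_0)^T+s^2P'HP'^T\big)}{\det G_0},\qquad H:=G-GA'^T(A'GA'^T)^{-1}A'G.
\]
We have $H=E(E^TG^{-1}E)^{-1}E^T$. Indeed, both sides give $0$ when applied to $A'^T$ and $E$ when applied to $G^{-1}E$, and the columns of $A'^T$ and $G^{-1}E$ span $\R^{2n-2}$. Since $G^{-1}=(I-aJ')/(1+a^2)$ and $G_0^{-1}=(I-a{\sf j})/(1+a^2)$, it follows that
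\[
\frac{\Phi(A_s)}{\Phi(A)}=\det(I+sP_0)^2+s^2\tr\Big((I-a{\sf j})\,P'E\,(I-aE^TJ'E)^{-1}(P'E)^T\Big)+O(s^3).
\]
Let $P_i\in\R^{2\times 2}$ have columns $P'e_i$ and $P'f_i$. We use the identities $(I-a\kappa{\sf j})^{-1}=(I+a\kappa{\sf j})/(1+a^2\kappa^2)$ and $P_i\,{\sf j}\,P_i^T=(\det P_i)\,{\sf j}$. They give, uniformly for bounded $P$,
\begin{equation}\label{eq:expansion}
\Phi(A_s)/\Phi(A)=1+2s\tr P_0+s^2q(P)+O(s^3),
\end{equation}
where $q$ is the quadratic form
\[
q(P):=(\tr P_0)^2+2\det P_0+\sum_{i=1}^k\frac{\|P_i\|^2+2a^2\kappa_i\det P_i}{1+a^2\kappa_i^2}+\sum_{j=1}^l|P'g_j|^2.
\]

\smallskip
\noindent{\bf Step 3: the test function.} Identify $\R^2$ with $\mathbb C$ and let $F(z,t):=(1+|z|^2/4-{\rm i}t)^{-Q}$. Then $F$ is smooth, $F$ and $\nabla F$ are in $L^2(\HH^n)$, and a direct computation gives $Y_iF=-{\rm i}X_iF$ for every $i$. So the real $2\times2$ matrix with columns $X_iF,Y_iF$ has trace $0$, determinant $-|X_iF|^2$ and squared Hilbert--Schmidt norm $2|X_iF|^2$. By symmetry, $c_F:=\int|X_iF|^2>0$ does not depend on $i$.

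The first two coordinate vectors, the pairs $e_i/\sqrt{\kappa_i},\,f_i/\sqrt{\kappa_i}$ and the vectors $\sqrt n\,g_j$ can be completed to a symplectic basis of $\R^{2n}$. Let $S$ be the symplectic matrix sending this basis to the standard one, and let $P:=\nabla(F\circ S)$. Evaluating the right-hand sides at $Sx$, we have
\[
P_0=(X_1F\ \ Y_1F),\qquad P_i=\sqrt{\kappa_i}\,(X_{i+1}F\ \ Y_{i+1}F),\qquad P'g_j=n^{-1/2}X_{k+1+j}F.
\]
Since $\kappa-a^2\kappa^2\le1/(4a^2)$ for all $\kappa$, we conclude that
\[
\int_{\HH^n}q(P)=c_F\Big(-2+2\sum_{i=1}^k\frac{\kappa_i-a^2\kappa_i^2}{1+a^2\kappa_i^2}+\frac ln\Big)\le c_F\Big(-2+\frac{k}{2a^2}+1\Big)<0.
\]
Multiplying $F\circ S$ by a cutoff function on a large ball $B$ changes its horizontal differential by an arbitrarily small amount in $L^2$. So there is $\varphi\in C_c^\infty(B;\R^2)$ with $\int q(\nabla\varphi)<0$. The linear term in \eqref{eq:expansion} has integral $2s\int(X_1\varphi_1+Y_1\varphi_2)=0$. Hence $\fint_B\Phi(A+s\nabla(\varphi,0))<\Phi(A)$ for small $s\ne0$.
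\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minors}]
The upper semicontinuous function $\widehat\Phi/\Phi$ attains its maximum $\kappa$ on the compact set $\{AA^T=I\}$ at some $A_0$. For invertible $L$ we have $\widehat\Phi(LA)=(\det L)^2\widehat\Phi(A)$, and $\Phi$ vanishes on matrices of rank less than $m$. Therefore $\widehat\Phi\le\kappa\,\Phi$ everywhere. By Lemma \ref{lem:second} there is $\varphi\in C_c^\infty(\BB;\R^m)$ with $\fint_\BB\Phi(A_0+\nabla\varphi)<\Phi(A_0)$. On the other hand, by Lemma \ref{lem:relax}.(i),
\[
\kappa\,\Phi(A_0)=\widehat\Phi(A_0)\le\fint_\BB\widehat\Phi(A_0+\nabla\varphi)\le\kappa\fint_\BB\Phi(A_0+\nabla\varphi).
\]
This forces $\kappa=0$, so $\widehat\Phi\equiv0$. We conclude by \eqref{eq:Phi}, because $\det(AA^T)$ is the sum of the squares of the $m\times m$ minors of $A$.
\end{proof}

In the next statement a matrix $A\in\R^{(1+2n)\times2n}$ is written as $(\nu;V)$, where $\nu$ is its first row. Later $\nu$ will be the gradient of a test function and $|V|$ will play the role of the weight. The second term in $f$ will control the measure of the set where the test function varies.

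\begin{proposition}\label{prop:zero}
Let $1\le p<Q/n$ and $f(\nu;V):=|\nu|^p|V|^{Q-p}+|\nu||V|^{Q-1}$. Then $\widehat f\equiv0$.
\end{proposition}

\begin{proof}
We argue by induction on the rank. Clearly $\widehat f(0)=0$. Let $1\le m\le2n$ and assume that $\widehat f$ vanishes on matrices of rank less than $m$.

\smallskip
\noindent{\bf Step 1.} We claim that for all $L\in\R^{(1+2n)\times m}$, $A'\in\R^{m\times2n}$ and $S\in{\rm SL}_m(\R)$ there is a diagonal matrix $\Delta$, with diagonal entries in $[1,C(m)]$, such that
\begin{equation}\label{eq:SL}
\widehat f(LA')\le\widehat f(L\Delta SA').
\end{equation}
Let $e_1,\dots,e_m$ be the standard basis of $\R^m$. Suppose first that $S=I+\lambda e_ie_j^T$, with $i\ne j$, is an elementary shear. Put $T_\pm:=I\pm(e_j+\lambda e_i)e_j^T$. Then $T_-$ is singular, and $T_+=\Delta S$ with $\Delta=I+e_je_j^T$. Lemma \ref{lem:relax}.(ii), applied to $LT_\pm A'$, and the inductive hypothesis give \eqref{eq:SL}. A general $S$ is a product of a number of elementary shears bounded in terms of $m$. The conjugate of an elementary shear by a diagonal matrix is again an elementary shear, so \eqref{eq:SL} follows by iteration.

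\smallskip
\noindent{\bf Step 2: the case $m\le n$.} Let $A=(\nu;V)$ have rank $m$. If $\nu=0$, then $f(A)=0$. Otherwise write $V=V_0+w\nu$, where $w$ is a column and the rows of $V_0$ are orthogonal to $\nu$. Then $V_0$ has rank $m-1$. The matrix $A$ is the midpoint of $(2\nu;V_0)$ and $(0;V_0+2w\nu)$, whose difference has rank one. Hence $\widehat f(A)\le\widehat f(2\nu;V_0)$.

If $m=1$ then $V_0=0$ and we are done. If $m\geq 2$, write $V_0=L_0V'$, where $V'$ has $m-1$ rows. Apply \eqref{eq:SL} with $L=1\oplus L_0$, $A'=(2\nu;V')$ and $S={\rm diag}(\lambda^{m-1},\lambda^{-1},\dots,\lambda^{-1})$. Since $\widehat f\le f$, with constants independent of $\lambda$ we get
\[
\widehat f(A)\lesssim\lambda^{(m-1)p-(Q-p)}+\lambda^{(m-1)-(Q-1)}=\lambda^{mp-Q}+\lambda^{m-Q}.
\]
As $mp\le np<Q$, letting $\lambda\to\infty$ gives $\widehat f(A)=0$.

\smallskip
\noindent{\bf Step 3: the case $m\ge n+1$.} Fix $L\in\R^{(1+2n)\times m}$. If $A'\in\R^{m\times2n}$ has rank $m$, then $S:=\det(A'A'^T)^{1/(2m)}(A'A'^T)^{-1/2}$ has determinant $1$, and $|SA'|=\det(A'A'^T)^{1/(2m)}$. Since $f(A)\le2|A|^Q$, \eqref{eq:SL} gives
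\[
\widehat f(LA')\le C_L\det(A'A'^T)^{Q/(2m)}.
\]
By the inductive hypothesis this also holds if $A'$ has smaller rank. Now $Q\le2m$, so Lemma \ref{lem:relax}.(i) and Jensen's inequality imply
\[
\widehat f(LA')\le C_L\Big(\fint_\BB\det\big((A'+\nabla\varphi)(A'+\nabla\varphi)^T\big)\Big)^{Q/(2m)}
\]
for every $\varphi\in C_c^\infty(\BB;\R^m)$. By Theorem \ref{thm:minors}, $\widehat f(LA')=0$. Every matrix of rank $m$ has the form $LA'$, so the induction is complete.
\end{proof}

\section{Weights with small energy at one scale}\label{sec:onescale}

Throughout this section $1\le p<Q/n$, and implicit constants depend only on $n$ and $p$. We first use Proposition \ref{prop:zero} to produce a building block.

\begin{lemma}\label{lem:block}
For every $\eta_0>0$ there exist smooth maps $w\colon\HH^n\to\R$ and $v\colon\HH^n\to\R^{2n}$, a positive Lipschitz function $\rho$, and an open set $O\Subset\BB$ such that:
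\begin{itemize}
\item[(i)] $w=\pi_1$, $v=\pi$ and $\rho=1$ outside a compact subset of $\BB$;
\item[(ii)] $|\nabla v|\le\rho$ everywhere, and $w$ is locally constant on $O$;
\item[(iii)] $\int_{\BB\setminus O}\big(|\nabla w|^p\rho^{Q-p}+\rho^Q\big)<\eta_0|\BB|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eps>0$. Proposition \ref{prop:zero}, at the matrix $(\nabla\pi_1;I)$, gives smooth $w_0$ and $v$, equal to $\pi_1$ and $\pi$ outside a compact subset of $\BB$, with $\int_\BB f(\nabla w_0;\nabla v)<\eps$. If $\rho:=\max\{|\nabla v|,c\}$ with $c\in(0,1)$ small, then
\[
\int_\BB\big(|\nabla w_0|^p\rho^{Q-p}+|\nabla w_0|\rho^{Q-1}\big)<\eps.
\]
Choose a smooth function $\tau\colon\HH^n\to(0,\frac12]$ that approximates $\frac14\min\{1,|\nabla w_0|/\rho\}$ from above, so closely that $\int_\BB\tau\rho^Q<\eps$. The lower bound on $\tau$ gives
\[
\tau^{1-p}|\nabla w_0|^p\rho^{Q-p}\le4^p\big(|\nabla w_0|^p\rho^{Q-p}+|\nabla w_0|\rho^{Q-1}\big).
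\]
So for $c'>0$ small the function $W:=(2|\nabla w_0|/\tau+c')^p\rho^{Q-p}+\rho^Q$ satisfies $\int_\BB\tau W\lesssim\eps$. Take a ball $B'\Subset\BB$ with $\int_{\BB\setminus B'}W<\eps$, and $\chi\in C_c^\infty(\BB;[0,1])$ equal to $1$ on $B'$.

We now compose $w_0$ with a staircase. Let $h\colon\R\to[0,1]$ be smooth, with $h=0$ on $(-\infty,0]$, $h=1$ on $[1,\infty)$ and $|h'|\le2$. Denoting by $\{s\}$ the fractional part of $s$, the function $\Sigma(s,\tau):=\lfloor s\rfloor+h(\{s\}/\tau)$ is smooth on $\R\times(0,1)$. For $k\in\mathbb N$ and $\alpha\in[0,1]$ set
\[
w_1:=k^{-1}\big(\Sigma(kw_0+\alpha,\tau)-\alpha\big),\qquad w:=w_0+\chi\,(w_1-w_0).
\]
Then $|w_1-w_0|\le1/k$. For $k$ large, uniformly in $\alpha$, we have $|\nabla w|\le2|\nabla w_0|/\tau+c'$ on $\BB$. Moreover $w_1$ is locally constant outside the closed set $Z_\alpha$ of points $x$ with $\{kw_0(x)+\alpha\}\le\tau(x)$.

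A given point $x$ belongs to $Z_\alpha$ for a set of parameters $\alpha$ of measure $\tau(x)$. Hence for some $\alpha$ we have $\int_{\BB\cap Z_\alpha}W\le\int_\BB\tau W\lesssim\eps$. With $O:=B'\setminus Z_\alpha$, the integral in (iii) is $\lesssim\eps$, and it suffices to take $\eps$ small.
\end{proof}

Many small copies of the block lower the energy of an arbitrary function. It is essential that the constant $\Lambda$ below does not depend on that function.

\begin{proposition}\label{prop:step}
For every $\eta>0$ there exists $\Lambda\ge1$ with the following property. Let $r>0$, let $S\subset\HH^n$ be compact, and let $u$ be a smooth nonconstant function that is locally constant outside $S$. Then there exist a compact set $S'\subset N_{4r}(S)$, a smooth function $u'$ and a function $\varrho\colon\HH^n\to[\Lambda^{-1},\Lambda]$ such that:
\begin{itemize}
\item[(a)] $u'=u$ outside $N_{4r}(S)$, and $u'$ is locally constant outside $S'$;
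\item[(b)] $\varrho=1$ outside $N_{7r}(S)$, and $\log\varrho$ is $(\Lambda/r)$-Lipschitz;
\item[(c)] if $\gamma$ is a Lipschitz curve contained in $\overline B_r(\gamma_0)$ with $\sfd(\gamma_0,\gamma_1)=r$, then either $\varrho\ge1$ along $\gamma$ or $\int_\gamma\varrho\,\d s\ge4r$;
\item[(d)] $\int_{B_r(x)}|\nabla u'|^p\varrho^{Q-p}\le\eta\int_{B_{5r}(x)}|\nabla u|^p$ for every $x$;
\item[(e)] $\int_{B_r(x)\cap N_{r/\Lambda}(S')}\varrho^Q\le\eta|B_r(x)|$ and $|B_r(x)\setminus N_{r/\Lambda}(S')|\ge r^Q/\Lambda$ for every $x$.
\end{itemize}
\end{proposition}

\begin{proof}
By scaling we assume $r=1$. Let $\eta_0\in(0,1)$ be small, to be fixed in terms of $\eta,n,p$. Let $w,v,\rho,O$ be given by Lemma \ref{lem:block}, and take $\chi\in C_c^\infty(\BB;[0,1])$ with $\chi=1$ on $O$. Let $\eps\in(0,\frac14]$ satisfy $\eps\sup|\nabla\chi|\le1$. In Step 2 we will require $\eps$ to be smaller, depending only on $v$ and $\rho$.

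The left translates of $(0,1)^{2n}\times(0,\frac12)$ by the subgroup $\Z^{2n}\times\frac12\Z$ tile $\HH^n$ up to a null set. We apply Vitali's theorem in this box and translate. This gives $\eps'>0$ and a family $\mathcal B$ of disjoint balls, with radii in $[\eps',\eps]$, such that
\begin{equation}\label{eq:packing}
\Big|B_1(x)\setminus\bigcup\mathcal B\Big|\le\eta_0\qquad\text{for every }x.
\end{equation}
None of these choices depends on $u$ or $S$.

\smallskip
\noindent{\bf Step 1: the function and the set.} Take a partition of unity at scale $1$ and set $\bar u:=\sum_iu_{B_1(x_i)}\psi_i$. Since balls are connected, $\bar u=u$ outside $N_3(S)$. By \eqref{eq:jerison}, for every $x$,
\begin{equation}\label{eq:Gamma}
|\nabla\bar u|+|\nabla\nabla\bar u|\lesssim\Gamma(x):=\int_{B_5(x)}|\nabla u|\qquad\text{on }B_2(x).
\end{equation}
Let $\mathcal B'$ be the finite family of balls in $\mathcal B$ that meet $N_3(S)$. They are contained in $N_4(S)$. For $B=B_s(y)\in\mathcal B'$ put $a_B:=|\nabla\bar u(y)|$, and choose $U_B\in{\rm U}(n)$ such that $\nabla\bar u(y)$ is $a_B$ times the first row of $U_B$. Define
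\[
T_B(x):=U_B\,\delta_{1/s}(y^{-1}x),\qquad\ell_B:=\bar u(y)+a_B\,s\,\pi_1\circ T_B,\qquad O_B:=T_B^{-1}(O).
\]
Thus $T_B$ is a similarity from $B$ onto $\BB$, $\ell_B(y)=\bar u(y)$ and $\nabla\ell_B\equiv\nabla\bar u(y)$. We set
\[
u':=\bar u+(\chi\circ T_B)(\ell_B-\bar u)+a_B\,s\,(w-\pi_1)\circ T_B\qquad\text{on }B\in\mathcal B',
\]
and $u':=\bar u$ elsewhere. This function is smooth, and on $O_B$ it equals $\bar u(y)+a_B\,s\,w\circ T_B$. So (a) holds with
\[
S':=\Big(N_3(S)\cup\bigcup_{B\in\mathcal B'}\overline B\Big)\setminus\bigcup_{B\in\mathcal B'}O_B.
\]

\smallskip
\noindent{\bf Step 2: the weight.} On $B=B_s(y)\in\mathcal B'$ put $\tilde\rho:=\rho\circ T_B$ and $\tilde v:=\pi(y)+s\,U_B^{-1}v\circ T_B$. Elsewhere put $\tilde\rho:=1$ and $\tilde v:=\pi$. Then $\tilde v$ is smooth, $|\nabla\tilde v|\le\tilde\rho$ and $|\tilde v-\pi|\le K\eps$, where $K:=\sup|v-\pi|$. We claim that if $\eps$ is small enough then, for some $c_0=c_0(n)\in(0,1]$,
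\begin{equation}\label{eq:length}
\int_\gamma\tilde\rho\,\d s\ge c_0\qquad\text{for every Lipschitz curve $\gamma$ with }\sfd(\gamma_0,\gamma_1)=1.
\end{equation}
Let $\ell$ be the integral, and assume $\ell\le1$. The curves $\alpha:=\pi\circ\gamma-\pi(\gamma_0)$ and $\beta:=\tilde v\circ\gamma-\tilde v(\gamma_0)$ start at the origin and have lengths at most $1/\min\rho$ and $\ell$, respectively. Their difference $e:=\alpha-\beta$ satisfies $|e|\le2K\eps$. Thus $|\alpha_1|\le\ell+2K\eps$. Integration by parts gives
\[
\int\sigma(\alpha,\dot\alpha)=\int\sigma(\beta,\dot\beta)+\int\sigma(e,\dot\alpha+\dot\beta)+\sigma(\beta_1,e_1),
\]
whose absolute value is at most $\ell^2+2K\eps(2+1/\min\rho)$. By \eqref{eq:area} we get $1=\sfd(\gamma_0,\gamma_1)\lesssim\ell+K'\sqrt\eps$, with $K'$ depending only on $v$ and $\rho$. This proves \eqref{eq:length}.

Let $\zeta\colon\HH^n\to[1,4/c_0]$ be a $(4/c_0)$-Lipschitz function equal to $4/c_0$ on $N_6(S)$ and to $1$ outside $N_7(S)$. We define $\varrho:=\zeta\tilde\rho$. The radii of the balls are at least $\eps'$, so the bounds on $\varrho$ and (b) hold for $\Lambda$ large, independently of $u$ and $S$. If a curve as in (c) meets no ball of $\mathcal B'$, then $\varrho\ge1$ along it. Otherwise it is contained in $N_6(S)$, and \eqref{eq:length} gives $\int_\gamma\varrho\,\d s\ge4$. This proves (c).

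\smallskip
\noindent{\bf Step 3: the energy.} Fix $x$, and let $B\in\mathcal B'$ be a ball of radius $s$ that meets $B_1(x)$. Then $B\subset B_2(x)$. By \eqref{eq:Gamma}, on $B$ we have $|\nabla(\bar u-\ell_B)|\lesssim s\,\Gamma(x)$ and $|\bar u-\ell_B|\lesssim s^2\,\Gamma(x)$. Since $s\sup|\nabla\chi|\le1$, it follows that
\[
|\nabla u'|\lesssim\Gamma(x)\big(1+|\nabla w|\circ T_B\big)\qquad\text{on }B.
\]
Recall that $\nabla u'=0$ on $O_B$ and that $\zeta\lesssim1$. By Lemma \ref{lem:block}.(iii) and H\"older's inequality,
\[
\int_B|\nabla u'|^p\varrho^{Q-p}\lesssim\Gamma(x)^p\big(\eta_0+\eta_0^{(Q-p)/Q}\big)|B|.
\]
On the balls of $\mathcal B\setminus\mathcal B'$ we have $\nabla u'=0$. By \eqref{eq:packing}, the part of $B_1(x)$ not covered by $\mathcal B$ contributes $\lesssim\eta_0\Gamma(x)^p$. Summing, and using $\Gamma(x)^p\lesssim\int_{B_5(x)}|\nabla u|^p$, we obtain (d) for $\eta_0$ small.

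\smallskip
\noindent{\bf Step 4: the measure.} For $t\in(0,\frac12)$ let $O_t:=\{y:\sfd(y,\HH^n\setminus O)>t\}$. Fix $t$ so small that
\[
\int_{\BB\setminus O_t}\rho^Q<\eta_0|\BB|,\qquad|\BB\setminus B_{1-t}(0)|<\eta_0|\BB|.
\]
The open set $O_t$ is not empty, because $\fint_\BB\rho^Q\ge|\fint_\BB\nabla v|^Q=1$. If $\Lambda\ge1/(t\eps')$, then $N_{1/\Lambda}(S')$ is disjoint from $T_B^{-1}(O_t)$ for every $B\in\mathcal B'$, and from $(1-t)B$ for every $B\in\mathcal B\setminus\mathcal B'$. Together with \eqref{eq:packing}, this shows that the integral in (e) is $\lesssim\eta_0$.

Finally, if $\eta_0<|B_{1/2}(0)|$, then $B_1(x)$ contains a ball of $\mathcal B$. So $|B_1(x)\setminus N_{1/\Lambda}(S')|\ge(\eps')^Q\min\{|O_t|,|B_{1/2}(0)|\}$. Hence (e) holds for $\eta_0$ small and $\Lambda$ large.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We saw in Section \ref{sec:prelim} that (i) and (ii) in Theorem \ref{thm:main} are equivalent. By H\"older's inequality, the $p$-Poincar\'e inequality implies those with larger exponents. So it remains to prove the following statement.

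\begin{theorem}\label{thm:main2}
Let $n\ge1$.
\begin{itemize}
\item[(A)] Every metric doubling deformation of $\HH^n$ satisfies the $(Q/n)$-Poincar\'e inequality, with constants depending only on its data.
\item[(B)] For every $1\le p<Q/n$ there exists a metric doubling deformation of $\HH^n$ that does not satisfy the $p$-Poincar\'e inequality.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of {\rm (A)}]
Let $p=Q/n$, let $u$ be $\sfD$-Lipschitz and set $g:=\lip_\sfD u$. We apply Proposition \ref{prop:median} with $\theta=2^{-Q-2}$. If $B'\subset B$ are balls and $B'$ has half the radius of $B$, then the two exceptional sets do not cover $B'$. Hence
\begin{equation}\label{eq:chain}
|c_B-c_{B'}|\lesssim I(B)+I(B').
\end{equation}
Given $x\ne y$, let $r:=\sfd(x,y)$. For $j\ge0$ let $B_j:=B_{2^{1-j}r}(x)$ and $B_j':=B_{2^{-j}r}(y)$, and notice that $B'_0\subset B_0$. By \eqref{eq:reverse} and the comparison between $\sfd$-balls and $\sfD$-balls,
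\[
I(B_j)\lesssim\theta_0^{\,j/Q}\,\sfD(x,y)\big(M_{C\sfD(x,y)}g^p(x)\big)^{1/p},
\]
and similarly for $B_j'$ and $y$. In particular $I(B_j)\to0$, so $c_{B_j}\to u(x)$ by continuity of $u$. Likewise $c_{B_j'}\to u(y)$. Summing \eqref{eq:chain} along the two chains gives the assumption of Proposition \ref{prop:pointwise}.
\end{proof}

\begin{proof}[Proof of {\rm (B)}]
Let $\Lambda$ be given by Proposition \ref{prop:step} for $\eta:=\frac12\cdot 20^{-Q}$, and let $r_k:=(1000\Lambda)^{-k}$ for $k\in\Z$. In this proof implicit constants depend on $n$, $p$ and $\Lambda$.

\smallskip
\noindent{\bf Step 1: iteration.} Let $u_0$ be smooth, equal to $1$ on $B_{100}(0)$ and to $0$ outside $B_{101}(0)$, and let $S_0:=\overline B_{101}(0)\setminus B_{100}(0)$. For $k\ge0$, apply Proposition \ref{prop:step} to $(r_k,S_k,u_k)$ and call the outcome $(S_{k+1},u_{k+1},\varrho_k)$. Set
\[
\omega_k:=1\ \text{ for }k\le0,\qquad\omega_{k+1}:=\omega_k\varrho_k\ \text{ and }\ U_k:=N_{10r_k}(S_k)\ \text{ for }k\ge0.
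\]
Then $N_{r_k}(U_{k+1})\subset U_k$ and $U_{k+1}\subset N_{r_k/\Lambda}(S_{k+1})$. Outside $U_k$ we have $\omega_j=\omega_k$ and $u_j=u_k$ for all $j\ge k$. By (b), the Lipschitz constant of $\log\omega_k$ is at most $2\Lambda/r_{k-1}=1/(500r_k)$. Hence, for all $k\in\Z$,
\begin{equation}\label{eq:slow}
\omega_k(x)\le2\,\omega_k(y)\quad\text{if }\sfd(x,y)\le100r_k,\qquad\qquad r_{k+1}\omega_{k+1}\le\tfrac12r_k\omega_k.
\end{equation}
We multiply (d) by $\omega_k(x)^{Q-p}$ and integrate in $x$. By \eqref{eq:slow} and Fubini's theorem,
\begin{equation}\label{eq:energydecay}
\mathcal E_{k+1}\le20^Q\eta\,\mathcal E_k=\tfrac12\mathcal E_k,\qquad\text{where }\ \mathcal E_k:=\int|\nabla u_k|^p\omega_k^{Q-p}.
\end{equation}
Given a Borel set $F$, we also multiply the first inequality in (e) by $\omega_k(x)^Q$ and integrate over $x\in N_{r_k}(F)\cap U_k$. This gives
\begin{equation}\label{eq:massdecay}
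\int_{F\cap U_{k+1}}\omega_{k+1}^Q\le\frac12\int_{N_{r_k}(F)\cap U_k}\omega_k^Q.
\end{equation}

\smallskip
\noindent{\bf Step 2: the measure.} Define $\omega_\infty:=\omega_k$ outside $U_k$, for each $k\geq 0$, and $\omega_\infty:=0$ on $\bigcap_kU_k$. Let $\d\mu:=\omega_\infty^Q\,\d x$. We claim that for all $x\in\HH^n$, $k\in\Z$ and $k\le j\le\infty$,
\begin{equation}\label{eq:mass}
\int_{B_{r_k}(x)}\omega_j^Q\lesssim\big(r_k\omega_k(x)\big)^Q\lesssim\mu(B_{r_k}(x)).
\end{equation}
Let $k\ge0$. On $U_i\setminus U_{i+1}$ we have $\omega_j=\omega_{i+1}\le\Lambda\omega_i$ for all $j>i$. Therefore
\[
\omega_j^Q\le\Lambda^Q\Big(\omega_k^Q+\sum_{i>k}\chi_{U_i}\,\omega_i^Q\Big).
\]
Iterating \eqref{eq:massdecay}, we find $\int_{B_{r_k}(x)\cap U_i}\omega_i^Q\le2^{k-i}\int_{B_{3r_k}(x)}\omega_k^Q$. With \eqref{eq:slow}, this proves the first inequality in \eqref{eq:mass}. For the second one, notice that $\omega_\infty=\omega_{k+1}\ge\omega_k(x)/(2\Lambda)$ on $B_{r_k}(x)\setminus U_{k+1}$, and that this set has measure at least $r_k^Q/\Lambda$ by (e). The case $k<0$ follows from the case $k=0$, by covering and by packing $B_{r_k}(x)$ with unit balls.

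Since $\omega_{k+1}\approx\omega_k$ and $r_{k+1}\approx r_k$, \eqref{eq:mass} shows that $\mu$ is doubling.

\smallskip
\noindent{\bf Step 3: the distance.} For $j\in\Z$ let $\sfd_j(x,y)$ be the infimum of $\int_\gamma\omega_j\,\d s$ over all Lipschitz curves from $x$ to $y$. Given $x\ne y$, choose $k\in\Z$ with $100r_k\le\sfd(x,y)<100r_{k-1}$. We claim that
\begin{equation}\label{eq:distance}
\sfd_j(x,y)\approx r_k\,\omega_k(y)\qquad\text{for all }j\ge k.
\end{equation}

For the lower bound, let $i\ge0$ and let $\gamma$ be a curve from $x$ to $y$. Put $x_0:=x$, and let $x_{l+1}$ be the first point of $\gamma$ after $x_l$ at distance $r_i$ from $x_l$. The process stops at a point $x_L$ with $\sfd(x_L,y)<r_i$. Apply (c) to the piece $\gamma^l$ between $x_l$ and $x_{l+1}$. In the first alternative $\int_{\gamma^l}\omega_{i+1}\ge\int_{\gamma^l}\omega_i$. In the second one $\int_{\gamma^l}\omega_{i+1}\ge2r_i\omega_i(x_l)$, by \eqref{eq:slow}. In both cases $\int_{\gamma^l}\omega_{i+1}\ge\sfd_i(x_l,x_{l+1})$. Since $\sfd_i(x_L,y)\le2r_i\omega_i(y)$, we obtain
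\[
\sfd_{i+1}(x,y)\ge\sfd_i(x,y)-2r_i\omega_i(y).
\]
This is trivially true for $i<0$ as well. By \eqref{eq:slow} we have $\sfd_k(x,y)\ge50r_k\omega_k(y)$ and $\sum_{i\ge k}2r_i\omega_i(y)\le4r_k\omega_k(y)$. The lower bound in \eqref{eq:distance} follows.

For the upper bound, consider the Lipschitz function $\phi:=\sfd_j(x,\cdot)$, which satisfies $|\nabla\phi|\le\omega_j$ almost everywhere. Set $b_i:=r_i\,\omega_{\min\{i,j\}}$, so that $b_{i+1}\le b_i/2$. For every $z\in\HH^n$ and $i\in\Z$, \eqref{eq:jerison} gives
\[
\fint_{B_{r_i}(z)}|\phi-\phi_{B_{r_i}(z)}|\lesssim r_i\fint_{B_{r_i}(z)}\omega_j\lesssim b_i(z).
\]
Here we used \eqref{eq:mass} if $i\le j$ and \eqref{eq:slow} if $i>j$. The ball $B_{r_{k-2}}(y)$ contains $B_{r_{k-1}}(x)$ and $B_{r_{k-1}}(y)$. Telescoping from it along the balls centered at $x$ and at $y$, we get
\[
\sfd_j(x,y)=|\phi(y)-\phi(x)|\lesssim\sum_{i\ge k-2}\big(b_i(x)+b_i(y)\big)\lesssim r_k\,\omega_k(y).
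\]
This proves \eqref{eq:distance}.

The function $\sfD:=\limsup_{j\to\infty}\sfd_j$ is symmetric and satisfies the triangle inequality. By \eqref{eq:slow}, \eqref{eq:mass} and \eqref{eq:distance} it satisfies \eqref{eq:deformation}. So $(\HH^n,\sfD,\mu)$ is a metric doubling deformation.

\smallskip
\noindent{\bf Step 4: failure of the inequality.} The functions $u_k$ need not be $\sfD$-Lipschitz, so we regularize them. Fix $k\ge0$ and a maximal $r_k$-separated set $\{x_i\}$. By \eqref{eq:deformation} and \eqref{eq:mass}, the $\sfD$-distance between $B_{r_k}(x_i)$ and the complement of $B_{2r_k}(x_i)$ is $\gtrsim r_k\omega_k(x_i)$. Normalizing truncated $\sfD$-distance functions, we obtain $\sfD$-Lipschitz functions $\psi_i\ge0$, vanishing outside $B_{2r_k}(x_i)$, such that $\sum_i\psi_i=1$ and $\lip_\sfD\psi_i\lesssim1/(r_k\omega_k(x_i))$.

The finite sum $\bar u_k:=\sum_i(u_k)_{B_{r_k}(x_i)}\psi_i$ is $\sfD$-Lipschitz. By \eqref{eq:jerison} and \eqref{eq:slow},
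\[
\lip_\sfD\bar u_k\lesssim\frac1{\omega_k(x_i)}\fint_{B_{5r_k}(x_i)}|\nabla u_k|\qquad\text{on }B_{r_k}(x_i).
\]
Using \eqref{eq:mass} and \eqref{eq:energydecay}, we conclude that
\[
\int(\lip_\sfD\bar u_k)^p\,\d\mu\lesssim\sum_i\omega_k(x_i)^{Q-p}\int_{B_{5r_k}(x_i)}|\nabla u_k|^p\lesssim\mathcal E_k\le2^{-k}\mathcal E_0\longrightarrow0.
\]
On the other hand $u_k=u_0$ outside $U_0$, so $\bar u_k=1$ on $B_{80}(0)$ and $\bar u_k=0$ outside $B_{120}(0)$ for every $k$. On a fixed $\sfD$-ball containing $B_{200}(0)$, the mean oscillation of $\bar u_k$ is therefore bounded away from zero. So the $p$-Poincar\'e inequality fails.
\end{proof}

\begin{remark}
The deformation in (B) has to depend on $p$. By (A) and the self-improvement theorem of Keith and Zhong \cite{KZ08}, each deformation satisfies the $p$-Poincar\'e inequality for some $p<Q/n$ that depends only on its data. So the data of the examples necessarily degenerate as $p\to Q/n$.
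\end{remark}

\end{document}
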